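\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\cstu}{\mathrm{C}^*_u}
\newcommand{\roeq}{\mathrm{Q}^*_u}
\newcommand{\OCA}{\mathrm{OCA_T}}
\newcommand{\MA}{\mathrm{MA}_{\aleph_1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\NC}{NC}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Lifting isomorphisms of uniform Roe coronas]{Lifting isomorphisms of uniform Roe coronas,\\ and hyperbolicity}
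\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the lifting problem of Braga, Farah and Vignati for isomorphisms of uniform Roe coronas by finding a complete cohomological obstruction. Under forcing axioms, all automorphisms of the uniform Roe corona of an infinite finitely presented group lift if and only if the group is hyperbolic and its boundary has trivial second \v Cech cohomology. Under the same axioms we compute the outer automorphism group of the corona of every uniformly locally finite space with property~A. For a nonelementary hyperbolic group $\Gamma$ it is $\check H^2(\partial\Gamma;\Z)\rtimes\QI(\Gamma)$. The automorphisms that do not lift exist in ZFC, and for $\Z^3$ one of them changes the Fredholm index.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be an infinite uniformly locally finite (u.l.f.) metric space. The operators of finite propagation on $\ell_2(X)$ generate the \emph{uniform Roe algebra} $\cstu(X)$, and its quotient by the compact operators is the \emph{uniform Roe corona} $\roeq(X)$ (see \S\ref{S.prelim} for definitions). The rigidity problem for the algebras is now settled. Spaces with isomorphic uniform Roe algebras are coarsely equivalent (\cite{SW} under property~A, \cite{BBFKVW} in general), and even bijectively so (\cite{Vig}, see also \cite{Zh}).

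The study of the coronas was begun by Braga, Farah and Vignati in \cite{BFV}. Under the forcing axioms $\OCA$ and $\MA$, u.l.f.\ spaces with isomorphic coronas are coarsely equivalent (\cite{BFV,BBFKVW}), while under the Continuum Hypothesis they need not be (\cite{BrF}). These results compare the spaces, but they do not describe the isomorphisms. For the Calkin algebra such a description is available: $\OCA$ implies that all automorphisms are inner (\cite{Fa}). Our goal is the corresponding description for uniform Roe coronas. Two notions of lift are involved.

\begin{definition}
Let $X$ and $Y$ be u.l.f.\ metric spaces and let $\Lambda\colon\roeq(X)\to\roeq(Y)$ be an isomorphism.
\begin{enumerate}
\item $\Lambda$ is \emph{liftable on the diagonal} if its restriction to $\ell_\infty(X)/c_0(X)$ is induced by a strongly continuous $^*$-homomorphism $\ell_\infty(X)\to\cstu(Y)$.
\item $\Lambda$ is \emph{liftable} if it is induced by an isomorphism $\cstu(X')\to\cstu(Y')$, for some cofinite $X'\subseteq X$ and $Y'\subseteq Y$.
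\end{enumerate}
\end{definition}

Set theory enters this paper only through the following result.

\begin{theorem}[{\cite[Theorem 1.5]{BFV}}]\label{T.blackbox}
Under $\OCA$ and $\MA$, all isomorphisms between uniform Roe coronas of u.l.f.\ metric spaces are liftable on the diagonal.
\end{theorem}

What remains is a problem in ZFC.

\begin{problem}\label{P.lift}\emph{\textbf{(Lifting Problem for Uniform Roe Coronas)}}
If an isomorphism between uniform Roe coronas is liftable on the diagonal, must it be liftable?
\end{problem}

This is asked in \cite[Question 9.2]{BFV}, for isomorphisms whose inverse is also liftable on the diagonal and for a class of spaces which includes all those with property~A. A positive answer for free groups is given there, and the case of $\Z^2$ is left open. The answer turns out to depend on negative curvature and on topology at infinity. Our main result is proved in \S\ref{S.groups}.

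\begin{theorem}\label{T.main}
The following are equivalent for an infinite finitely presented group $\Gamma$.
\begin{enumerate}
\item For every u.l.f.\ space $Y$, every isomorphism $\roeq(\Gamma)\to\roeq(Y)$ which is liftable on the diagonal is liftable.
\item Every automorphism of $\roeq(\Gamma)$ which fixes $\ell_\infty(\Gamma)/c_0(\Gamma)$ pointwise is liftable.
\item $\Gamma$ is hyperbolic and $\check H^2(\partial\Gamma;\Z)=0$.
\end{enumerate}
\end{theorem}

Thus the answer is negative for $\Z^n$ with $n\geq2$, for $\mathrm{SL}_3(\Z)$ and for Thompson's group $F$. For the fundamental group of a closed hyperbolic $n$-manifold it is positive exactly when $n\neq3$. Together with Theorem~\ref{T.blackbox}, the proof gives an operator algebraic characterization of hyperbolicity.

\begin{corollary}\label{C.main}
Assume $\OCA$ and $\MA$, and let $\Gamma$ be an infinite finitely presented group. Then $\Gamma$ is hyperbolic if and only if the liftable automorphisms form a subgroup of countable index in $\mathrm{Aut}(\roeq(\Gamma))$. In that case the index is the cardinality of $\check H^2(\partial\Gamma;\Z)$.
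\end{corollary}

Behind these statements is an abelian group $\cH(X)$, defined in \S\ref{S.cocycles}. Informally, its elements are the magnetic potentials on $X$ whose field dies out at infinity, modulo gauge transformations and modulo potentials which themselves die out. The next theorem, proved in \S\ref{S.lifts}, decides Problem~\ref{P.lift} for each individual isomorphism.

\begin{theorem}\label{T.obstruction}
Let $X$ and $Y$ be u.l.f.\ metric spaces. To each isomorphism $\Lambda\colon\roeq(X)\to\roeq(Y)$ which is liftable on the diagonal one can associate a class $o(\Lambda)\in\cH(X)$ which vanishes if and only if $\Lambda$ is liftable. If $X$ has property~A, then every element of $\cH(X)$ is the class of an automorphism which fixes the diagonal pointwise.
\end{theorem}

Let $\NC(X)$ be the group of bijective coarse equivalences between cofinite subsets of $X$, modulo closeness. For a group $\Gamma$, let $\QI(\Gamma)$ be its quasi-isometry group. In \S\ref{S.out} we prove the following.

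\begin{theorem}\label{T.out}
Assume $\OCA$ and $\MA$. If $X$ is a u.l.f.\ metric space with property~A, then
\[
\Out(\roeq(X))\cong\cH(X)\rtimes\NC(X).
\]
If $\Gamma$ is a nonelementary hyperbolic group, then
\[
\Out(\roeq(\Gamma))\cong\check H^2(\partial\Gamma;\Z)\rtimes\QI(\Gamma).
\]
\end{theorem}

By contrast, for spaces with property~A the group $\Out(\cstu(X))$ consists of bijective coarse equivalences alone (\cite{BV}). The additional automorphisms of the corona can even be visible in $K$-theory.

\begin{theorem}\label{T.index}
There are an automorphism $\alpha$ of $\roeq(\Z^3)$ which fixes the diagonal pointwise, and a unitary in $M_2(\cstu(\Z^3))$ whose class in the corona is sent by $\alpha$ to an element of nonzero Fredholm index. In particular, $\alpha$ is not homotopic to a liftable automorphism.
\end{theorem}

Several ideas used below have earlier sources. The link between Problem~\ref{P.lift} and almost commuting monomial unitaries was made in \cite[\S9]{BFV}, where an example of Cornulier on $\Z^2$ is discussed. The description of automorphisms which fix a Cartan subalgebra by circle-valued cocycles is standard (\cite{Ren}). That a magnetic field which decays at infinity does not affect the essential spectrum is classical (see \cite{Le}), and Proposition~\ref{P.tame} is a version of this for coronas. Our analysis of $\cH(\Gamma)$ is modelled on the description of hyperbolicity by $\ell_\infty$-cohomology, due to Gersten and Mineyev (\cite{Ge,Mi}), with $c_0$ in place of $\ell_\infty$.

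After the preliminaries in \S\ref{S.prelim}, we define $\cH(X)$ in \S\ref{S.cocycles} and use it to build automorphisms. The obstruction is constructed in \S\ref{S.lifts}. In \S\ref{S.groups} we treat finitely presented groups, and \S\ref{S.out} contains the proofs of Theorems~\ref{T.out} and~\ref{T.index}. What we leave open is listed in \S\ref{S.remarks}.

\section{Preliminaries}\label{S.prelim}

\subsection{Uniform Roe algebras and their coronas}
All metric spaces are infinite and u.l.f., which means that $N_r=\sup_x|B_r(x)|<\infty$ for every $r$. Inner products are linear in the first variable. The entries of an operator $a$ on $\ell_2(X)$ are $a_{xy}=\langle a\delta_y,\delta_x\rangle$, and $a$ has \emph{propagation at most $r$} if $a_{xy}=0$ whenever $d(x,y)>r$. For such $a$ the Schur test gives
\begin{equation}\label{E.schur}
\|a\|\leq N_r\sup_{x,y}|a_{xy}|.
\end{equation}
The algebra $\cstu(X)$ is the norm closure of the operators of finite propagation. It contains the compact operators and the diagonal $\ell_\infty(X)$. We write $\pi$ for the quotient map modulo compact operators, so that $\roeq(X)=\pi(\cstu(X))$, and we write $a\equiv b$ if $a-b$ is compact. If $X'\subseteq X$ is cofinite, then $\roeq(X')=\roeq(X)$.

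A function $h\colon X^k\to\C$ \emph{vanishes at infinity} if for all $r,\eps>0$ only finitely many $k$-tuples of diameter at most $r$ satisfy $|h|>\eps$. We write $h\approx h'$ if $h-h'$ vanishes at infinity. By \eqref{E.schur}, an operator of finite propagation is compact if and only if its entries vanish at infinity.

We shall often use the following theorem of Johnson and Parrott.

\begin{theorem}[\cite{JP}]\label{T.JP}
If an operator on $\ell_2(X)$ commutes modulo compact operators with every element of $\ell_\infty(X)$, then it is a compact perturbation of an element of $\ell_\infty(X)$. In particular, $\pi(\ell_\infty(X))$ is maximal abelian in $\roeq(X)$.
\end{theorem}

\subsection{Coarse geometry}
A space $X$ has \emph{property A} if for all $r,\eps>0$ there are $S>0$ and nonnegative unit vectors $\xi_x\in\ell_2(X)$, supported in $B_S(x)$, such that $\|\xi_x-\xi_y\|\leq\eps$ whenever $d(x,y)\leq r$ (see \cite[\S11.5]{Roe}). This property passes to subspaces. Hyperbolic groups have it, since they have finite asymptotic dimension (\cite{RoeHyp}).

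Graphs are simple and connected and carry the path metric. A finitely generated group is identified with one of its Cayley graphs. A graph is \emph{coarsely simply connected} if, for some $m$, attaching discs along all closed paths of length at most $m$ makes it simply connected. This holds for finitely presented groups. We need three facts about hyperbolicity.

\begin{itemize}
\item[(H1)] A graph which is not hyperbolic contains arbitrarily long simple cycles $C$ whose own path metric satisfies $d_C\leq18\,d$ (\cite[Proposition~5.1]{HM}).
\item[(H2)] In a hyperbolic graph there is $m$ such that every closed path of positive length has a subpath of length at most $m$ which is not geodesic (\cite[III.H.1.13 and 1.14]{BH}).
\item[(H3)] Let $\Gamma$ be hyperbolic and let $P$ be its Rips complex with a large enough parameter. Then $P$ is contractible, and $\overline P=P\cup\partial\Gamma$ is a contractible compact metrizable space in which the diameters of the simplices of $P$ tend to zero (\cite{BM}). Hence the connecting map $\check H^2(\partial\Gamma;A)\to H^3_c(P;A)$ is an isomorphism for $A=\Z$ and $A=\R$.
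\end{itemize}

Here $H^*_c(P;A)$ is computed from finitely supported simplicial cochains. If $\tau$ is an antisymmetric function on the oriented edges of a graph and $\gamma$ is a path, then $\tau(\gamma)$ denotes the sum of $\tau$ along $\gamma$. For a function $\varphi$ on vertices, $d\varphi(x,y)=\varphi(y)-\varphi(x)$.

\subsection{Liftings}
An operator $W\colon\ell_2(X)\to\ell_2(Y)$ is \emph{essentially unitary} if $W^*W\equiv1$ and $WW^*\equiv1$.

\begin{lemma}\label{L.spatial}
An isomorphism $\Lambda\colon\roeq(X)\to\roeq(Y)$ is liftable if and only if there is an essentially unitary $W$ such that $\Lambda(\pi(a))=\pi(WaW^*)$ for all $a\in\cstu(X)$. In particular, the liftable automorphisms form a group.
\end{lemma}

\begin{proof}
An isomorphism $\cstu(X')\to\cstu(Y')$ is implemented by a unitary (\cite[Lemma 3.1]{SW}), and its extension by zero is essentially unitary.

Conversely, by the polar decomposition we may assume that $W$ is a partial isometry with kernel and cokernel of finite dimensions $k$ and $l$. Remove $k$ points from $X$ and $l$ points from $Y$, obtaining $X'$ and $Y'$. Multiplying $W$ on both sides by unitaries which are finite rank perturbations of the identity, we get a unitary $U\colon\ell_2(X')\to\ell_2(Y')$ with $U\equiv W$. The algebras $U\cstu(X')U^*$ and $\cstu(Y')$ contain the compact operators and have the same image under $\pi$. So they are equal.
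\end{proof}

\section{Asymptotic cocycles}\label{S.cocycles}

\begin{definition}
An \emph{asymptotic cocycle} on $X$ is a function $\theta\colon X^2\to\T$ such that
\[
\theta(x,y)\theta(y,z)\approx\theta(x,z).
\]
It is \emph{trivial} if $\theta(x,y)\approx\lambda(x)\overline{\lambda(y)}$ for some $\lambda\colon X\to\T$. The group of asymptotic cocycles under pointwise multiplication, modulo the trivial ones, is denoted by $\cH(X)$.
\end{definition}

Note that $\theta(x,x)\approx1$ and $\theta(y,x)\approx\overline{\theta(x,y)}$. If $a$ has finite propagation, let $\theta\cdot a$ be the operator with entries $\theta(x,y)a_{xy}$. It is bounded by \eqref{E.schur}. Comparing entries shows that
\begin{equation}\label{E.mult}
(\theta\cdot a)(\theta\cdot b)\equiv\theta\cdot(ab)\quad\text{and}\quad(\theta\cdot a)^*\equiv\theta\cdot a^*.
\end{equation}

\begin{lemma}\label{L.cocycle}
Let $\rho$ be a $^*$-homomorphism from $\roeq(X)$ into the Calkin algebra of $\ell_2(X)$ which fixes $\pi(\ell_\infty(X))$ pointwise. Then there is an asymptotic cocycle $\theta$, unique up to $\approx$, such that $\rho(\pi(a))=\pi(\theta\cdot a)$ for every $a$ of finite propagation.
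\end{lemma}

\begin{proof}
As $X$ is u.l.f., we can partition $X^2$ into sets $\{(f_j(y),y):y\in\operatorname{dom}f_j\}$, where each $f_j$ is a partial bijection of bounded displacement and each set $\{(x,y):d(x,y)\leq r\}$ is covered by finitely many of the pieces. Let $v_j$ be the partial isometry $\delta_y\mapsto\delta_{f_j(y)}$.

For $g\in\ell_\infty(X)$ put $g'=v_j^*gv_j\in\ell_\infty(X)$. Then $gv_j=v_jg'$ and $g'v_j^*=v_j^*g$. Therefore $\rho(\pi(v_j))\pi(v_j)^*$ commutes with $\pi(g)$. By Theorem~\ref{T.JP} it equals $\pi(g_j)$ for some $g_j\in\ell_\infty(X)$. Since $v_j^*v_j$ and $v_jv_j^*$ are diagonal, we get $\rho(\pi(v_j))=\pi(g_jv_j)$ and $|g_j|^2\equiv v_jv_j^*$. So $g_j$ can be chosen of modulus one on the range of $f_j$. Define $\theta(f_j(y),y)=g_j(f_j(y))$.

An operator of finite propagation is a finite sum $\sum h_jv_j$ with $h_j\in\ell_\infty(X)$, and the required formula follows. Applied to $v_iv_j$, it gives $(\theta\cdot v_i)(\theta\cdot v_j)\equiv\theta\cdot(v_iv_j)$ for all $i,j$, which is the cocycle identity. Applied to the $v_j$, it gives uniqueness.
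\end{proof}

For the converse we have to show that multiplication by $\theta$ is bounded on the corona.

\begin{definition}
An asymptotic cocycle $\theta$ is \emph{tame} if for all $r,\eps>0$ there are unit vectors $s(x)$, $x\in X$, in some Hilbert space such that
\[
|\theta(x,y)-\langle s(y),s(x)\rangle|\leq\eps
\]
for all but finitely many pairs with $d(x,y)\leq r$.
\end{definition}

\begin{proposition}\label{P.tame}
If $\theta$ is tame, there is an automorphism $\alpha_\theta$ of $\roeq(X)$ such that $\alpha_\theta(\pi(a))=\pi(\theta\cdot a)$ for all $a$ of finite propagation. It fixes the diagonal pointwise. If $X$ has property~A, then every asymptotic cocycle is tame.
\end{proposition}

\begin{proof}
Let $a$ have propagation at most $r$, fix $\eps>0$, and choose $s$ as in the definition. Let $V$ be the isometry $\delta_x\mapsto\delta_x\otimes s(x)$. The contraction $b\mapsto V^*(b\otimes1)V$ multiplies the entry $b_{xy}$ by $\langle s(y),s(x)\rangle$. It therefore preserves the compact operators and induces a contraction of the Calkin algebra. By \eqref{E.schur},
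\[
\|\pi(\theta\cdot a)\|\leq\|\pi(V^*(a\otimes1)V)\|+N_r\eps\|a\|\leq\|\pi(a)\|+N_r\eps\|a\|.
\]
Letting $\eps\to0$ and using \eqref{E.mult}, we obtain an endomorphism $\alpha_\theta$ of $\roeq(X)$. The cocycle $\overline\theta$ is also tame, and $\alpha_{\overline\theta}$ is the inverse of $\alpha_\theta$. The diagonal is fixed because $\theta(x,x)\approx1$.

Suppose that $X$ has property~A, and take vectors $\xi_x$ for $r$ and $\eps$. Put $s(x)=\sum_z\xi_x(z)\theta(z,x)\delta_z$. The supports of the $\xi_x$ are uniformly bounded, so
\[
\langle s(y),s(x)\rangle=\sum_z\xi_x(z)\xi_y(z)\theta(z,y)\overline{\theta(z,x)}\approx\theta(x,y)\langle\xi_y,\xi_x\rangle.
\]
Since $|1-\langle\xi_y,\xi_x\rangle|\leq\eps$ for $d(x,y)\leq r$, the cocycle $\theta$ is tame.
\end{proof}

\section{From lifts on the diagonal to lifts}\label{S.lifts}

We first show that the diagonal part of an isomorphism is spatial. Under an assumption on ghost projections, the main step is contained in \cite[Propositions 4.1 and 6.1]{BFV}. The argument below needs no such assumption.

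\begin{lemma}\label{L.rankone}
If an isomorphism $\Lambda\colon\roeq(X)\to\roeq(Y)$ is liftable on the diagonal, then there is an essentially unitary $W\colon\ell_2(X)\to\ell_2(Y)$ such that $\Lambda(\pi(g))=\pi(WgW^*)$ for all $g\in\ell_\infty(X)$.
\end{lemma}

\begin{proof}
Let $\Phi\colon\ell_\infty(X)\to\cstu(Y)$ be a strongly continuous lift, and let $p_x=\Phi(\chi_{\{x\}})$. These are orthogonal projections of finite rank, and $\Phi(g)=\sum_xg(x)p_x$ strongly. Since $\Lambda$ is unital, $1-\Phi(1)$ has finite rank. Since $\Lambda$ is injective, only finitely many $p_x$ are zero. It suffices to show that only finitely many $p_x$ have rank at least two. Indeed, we can then let $W\delta_x$ be a unit vector in the range of $p_x$ when $p_x$ has rank one, and let $W\delta_x=0$ otherwise.

Observe that for every projection $p$ on $\ell_2(Y)$ of rank at least two there is a contraction $f\in\ell_\infty(Y)$ such that
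\begin{equation}\label{E.nonscalar}
\operatorname{dist}(pfp,\C p)\geq\tfrac12.
\end{equation}
To see this, take orthonormal $\xi,\eta$ in the range of $p$ and sum the inequality $|\xi|^2+|\eta|^2\leq\big||\xi|^2-|\eta|^2\big|+2|\xi||\eta|$ over $Y$. Either $\sum\big||\xi|^2-|\eta|^2\big|\geq1$ or $\sum|\xi||\eta|\geq\frac12$. In the first case choose $f$ with $\langle f\xi,\xi\rangle-\langle f\eta,\eta\rangle\geq1$. In the second choose $f$ with $\langle f\xi,\eta\rangle\geq\frac12$.

Now suppose that infinitely many $p_x$ have rank at least two. For finite $F\subseteq Y$ we have $\|p_x\chi_F\|\to0$ as $x\to\infty$. So we can recursively choose distinct points $x_n$ and disjoint finite sets $Y_n\subseteq Y$ such that $q_n=p_{x_n}$ has rank at least two and $\|q_n(1-\chi_{Y_n})\|<2^{-n}$. Choose $f_n$ satisfying \eqref{E.nonscalar} for $q_n$. Put
\[
f=\sum_nf_n\chi_{Y_n}\in\ell_\infty(Y),\qquad q=\sum_nq_n=\Phi(\chi_{\{x_1,x_2,\dots\}})\in\cstu(Y).
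\]
Then $q\equiv\sum_nq_n\chi_{Y_n}$, and therefore
\[
qfq\equiv\sum_nq_n\chi_{Y_n}f_nq_n\equiv\sum_nq_nf_nq_n.
\]
So $b=\sum_nq_nf_nq_n$ belongs to $\cstu(Y)$, and it commutes with the range of $\Phi$. By Theorem~\ref{T.JP}, $\Lambda(\pi(\ell_\infty(X)))$ is maximal abelian in $\roeq(Y)$. Hence $b\equiv\Phi(g)$ for some $g\in\ell_\infty(X)$. This gives $\|q_nf_nq_n-g(x_n)q_n\|\to0$, contradicting \eqref{E.nonscalar}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.obstruction}]
Take $W$ as in Lemma~\ref{L.rankone}, and apply Lemma~\ref{L.cocycle} to $b\mapsto\pi(W)^*\Lambda(b)\pi(W)$. We obtain an asymptotic cocycle $\theta$ such that
\begin{equation}\label{E.form}
\Lambda(\pi(a))=\pi(W(\theta\cdot a)W^*)
\end{equation}
for all $a$ of finite propagation. Define $o(\Lambda)=[\theta]$.

If $W'$ is another choice, then $W^*W'$ commutes with $\ell_\infty(X)$ modulo compact operators. By Theorem~\ref{T.JP}, $W'\equiv W\lambda$ for some $\lambda\colon X\to\T$. The corresponding cocycle is $\overline{\lambda(x)}\theta(x,y)\lambda(y)$. So $o(\Lambda)$ is well defined.

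If $\Lambda$ is liftable, we can use the operator $W$ from Lemma~\ref{L.spatial}, and then $\theta\approx1$. Conversely, suppose that $\theta(x,y)\approx\lambda(x)\overline{\lambda(y)}$. By \eqref{E.form} and continuity, $W\lambda$ implements $\Lambda$. So $\Lambda$ is liftable by Lemma~\ref{L.spatial}.

Finally, if $\theta$ is tame, then taking $W=1$ shows that
\begin{equation}\label{E.oalpha}
o(\alpha_\theta)=[\theta].
\end{equation}
The last assertion of the theorem thus follows from Proposition~\ref{P.tame}.
\end{proof}

\section{Geometric conditions on groups}\label{S.groups}

\subsection{Failure of hyperbolicity}
The following result does not require property~A.

\begin{proposition}\label{P.nonhyp}
Let $X$ be a coarsely simply connected graph of bounded degree which is not hyperbolic. Then there is a one-parameter group $(\alpha_t)_{t\in\R}$ of automorphisms of $\roeq(X)$, fixing the diagonal pointwise, such that $\alpha_t$ is liftable for only countably many $t$.
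\end{proposition}

\begin{proof}
For functions $f,g$ on $X$ put
\[
\tau_{f,g}(x,y)=\tfrac12\big(f(x)+f(y)\big)\big(g(y)-g(x)\big).
\]

\emph{Step 1.} We find a function $f\colon X\to[0,1]$ with $f(x)\approx f(y)$, an $18$-Lipschitz function $g\colon X\to\R$, and simple cycles $C_n$ of lengths $L_n\to\infty$, such that $\tau=\tau_{f,g}$ satisfies
\begin{equation}\label{E.holonomy}
\tau(C_n)\geq L_n/5000.
\end{equation}

Fix a base point and let $|x|$ be the distance to it. Let $C=(c_i)_{i\in\Z/L}$ be a cycle as in (H1), with $L$ large. Its diameter in $X$ is at least $\lfloor L/2\rfloor/18$, so we may assume $|c_0|\geq L/80$. Put $q=\lfloor L/2000\rfloor$. Let $F$ and $G$ be the functions on $\Z/L$ which vanish outside $[0,4q]$ and interpolate linearly between the values
\[
\begin{array}{c|ccccc}
i&0&q&2q&3q&4q\\ \hline
F&0&1&1&0&0\\
G&0&0&q&q&0
\end{array}
\]
Define
\[
f_C(x)=\max_i\big(F(i)-18\,d(x,c_i)/q\big)_+,\qquad g_C(x)=\max_i\big(G(i)-18\,d(x,c_i)\big)_+.
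\]
These functions are $18/q$-Lipschitz and $18$-Lipschitz respectively, and by (H1) they extend $F$ and $G$. They vanish outside the set $Z_C=B_{5q}(c_0)$, on which $|x|\geq L/100$. Since $F=1$ where $G$ increases and $F=0$ where $G$ decreases, we have $\tau_{f_C,g_C}(C)=q$.

Choose such cycles $C_n$ recursively, with parameters $L_n$ and $q_n$. We take $L_n$ so large that $Z_{C_n}$ is at distance greater than $n$ from all $C_k$ and $Z_{C_k}$ with $k<n$, and that at most $q_n/36$ edges of $X$ meet $\bigcup_{k<n}Z_{C_k}$. Let $f=\max_nf_{C_n}$ and $g=\max_ng_{C_n}$. Then $f(x)\approx f(y)$ and $g$ is $18$-Lipschitz. The edges of $C_n$ which meet an earlier set $Z_{C_k}$ contribute at most $18$ each to $\tau(C_n)$, in absolute value. The other edges contribute $q_n$ in total. So $\tau(C_n)\geq q_n/2$, which gives \eqref{E.holonomy}.

\emph{Step 2.} We show that $\theta_t=e^{it\tau}$ is a tame asymptotic cocycle for each $t\in\R$. We have $\tau(x,y)\approx f(x)(g(y)-g(x))$, and so
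\begin{equation}\label{E.flat}
\tau(x,y)+\tau(y,z)-\tau(x,z)\approx(f(y)-f(x))(g(z)-g(y))\approx0.
\end{equation}
Given $N$, choose continuous functions $\phi_0,\dots,\phi_N\colon[0,1]\to[0,1]$ with $\sum\phi_j^2=1$ and $\phi_j$ supported within $1/N$ of $j/N$. Put
\[
s(x)=\big(\phi_j(f(x))\,e^{itjg(x)/N}\big)_{j=0}^N.
\]
These are unit vectors, and
\[
\langle s(y),s(x)\rangle\approx\sum_j\phi_j(f(x))^2e^{itj(g(y)-g(x))/N}.
\]
For $d(x,y)\leq r$ the right side is within $18r|t|/N$ of $e^{itf(x)(g(y)-g(x))}$. As $N$ is arbitrary, $\theta_t$ is tame. Let $\alpha_t=\alpha_{\theta_t}$. Clearly $\alpha_s\alpha_t=\alpha_{s+t}$.

\emph{Step 3.} Suppose that $\alpha_t$ is liftable. By Theorem~\ref{T.obstruction} and \eqref{E.oalpha}, $\theta_t$ is trivial. So on the oriented edges of $X$ we can write
\[
t\tau=d\varphi_t+2\pi k_t+\eta_t,
\]
where $k_t$ and $\eta_t$ are antisymmetric, $k_t$ is integer-valued, and $\eta_t$ tends to zero at infinity.

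Let $m$ witness coarse simple connectivity, and call a closed path \emph{short} if its length is at most $m$. By \eqref{E.flat}, $2\pi k_t(\gamma)=t\tau(\gamma)-\eta_t(\gamma)$ tends to zero as the short path $\gamma$ tends to infinity. Thus $\gamma\mapsto k_t(\gamma)$ is a finitely supported integer-valued function on the set of short paths. There are only countably many such functions.

Suppose that $t$ and $t'$ give the same function. Then $k_t-k_{t'}$ vanishes on all short paths, and hence on all closed paths. Therefore
\[
(t-t')\tau(C_n)=(\eta_t-\eta_{t'})(C_n).
\]
The right side is $o(L_n)$, because $C_n$ uses each edge at most once. By \eqref{E.holonomy}, $t=t'$. So only countably many $\alpha_t$ are liftable.
\end{proof}

\subsection{Hyperbolic groups}
In this subsection $\Gamma$ is an infinite hyperbolic group and $P$ is as in (H3). Cochains on $P$ are alternating simplicial cochains. We shall prove the following.

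\begin{theorem}\label{T.hyp}
There is an isomorphism $\cH(\Gamma)\cong\check H^2(\partial\Gamma;\Z)$ which is equivariant under quasi-isometries.
\end{theorem}

Two lemmas are needed. The first is a weighted form of the linear isoperimetric inequality.

\begin{lemma}\label{L.dehn}
Let $\tau$ be an antisymmetric real function on the oriented edges of the Cayley graph of $\Gamma$. Suppose that, for each $l$, $\tau(\beta)\to0$ as the closed path $\beta$ of length at most $l$ tends to infinity. Then there is $\varphi\colon\Gamma\to\R$ such that $\tau-d\varphi$ tends to zero at infinity.
\end{lemma}

\begin{proof}
Take $m$ from (H2), and let $|e|$ be the distance from the identity to an edge $e$. By hypothesis there is a positive nonincreasing sequence $\rho_0(r)\to0$ such that $|\tau(\beta)|\leq\rho_0(|e|)$ whenever $\beta$ is a closed path of length at most $2m$ and $e$ is an edge of $\beta$. Put $\eps=1/(2m^2)$ and
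\[
\rho(r)=\max_{s\leq r}\rho_0(s)(1-\eps)^{r-s}.
\]
Then $\rho\geq\rho_0$, $\rho(r)\to0$, and $(1-\eps)\rho(r)\leq\rho(r+1)\leq\rho(r)$. Give each edge $e$ the weight $w(e)=\rho(|e|)$, and let $w(\gamma)$ be the total weight of a path $\gamma$. We claim that
\begin{equation}\label{E.iso}
|\tau(\gamma)|\leq2w(\gamma)\quad\text{for every closed path }\gamma.
\end{equation}

We use induction on the length of $\gamma$, the case of length zero being trivial. By (H2), $\gamma$ has a subpath $\sigma$ of length $l\leq m$ which can be replaced by a strictly shorter path $\sigma'$. Call the resulting closed path $\gamma'$, and let $\beta$ be $\sigma$ followed by the reverse of $\sigma'$. Let $\mu$ be the largest weight of an edge of $\beta$. Then $|\tau(\beta)|\leq\mu$. Since $\beta$ has diameter at most $m$, each of its edges has weight at least $(1-m\eps)\mu$. Hence
\[
w(\gamma)-w(\gamma')\geq l(1-m\eps)\mu-(l-1)\mu\geq\mu/2.
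\]
So $|\tau(\gamma)|\leq|\tau(\gamma')|+\mu\leq2w(\gamma')+\mu\leq2w(\gamma)$, which proves \eqref{E.iso}.

Let $\varphi(x)$ be the infimum of $\tau(\gamma)+2w(\gamma)$ over all paths $\gamma$ from the identity to $x$. Closing up with a fixed return path and using \eqref{E.iso}, we see that $\varphi(x)$ is finite. For an edge $e=(x,y)$ we have $\varphi(y)\leq\varphi(x)+\tau(x,y)+2w(e)$, and the same holds with $x$ and $y$ exchanged. Thus $|\tau(e)-d\varphi(e)|\leq2w(e)$.
\end{proof}

\begin{lemma}\label{L.primitive}
Every finitely supported real $3$-cocycle $z$ on $P$ is the coboundary of a real $2$-cochain which tends to zero at infinity.
\end{lemma}

\begin{proof}
By (H3), $[z]$ is the image of a class $\zeta\in\check H^2(\partial\Gamma;\R)$ under the connecting map. By continuity of \v Cech cohomology, $\zeta$ is pulled back from a finite polyhedron $K\subseteq\R^n$ along a continuous map $\psi\colon\partial\Gamma\to K$. Represent the class on $K$ by a closed $2$-form near $K$. After multiplying by a cutoff function we have a smooth compactly supported $2$-form $\Omega$ on $\R^n$ which is closed on a neighbourhood $O$ of $K$.

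Extend $\psi$ to a continuous map $\overline P\to\R^n$. Then make it affine on each simplex of $P$, keeping its values at the vertices. The result is still continuous, because the diameters of the simplices tend to zero. For the same reason the cochain
\[
\omega_0(\sigma)=\int_{\psi(\sigma)}\Omega
\]
tends to zero at infinity. All but finitely many simplices are mapped into $O$. By Stokes' theorem $\omega_0$ is a cocycle on these, and it represents the restriction of the class $\psi^*[\Omega]$, which extends $\zeta$ to a neighbourhood of $\partial\Gamma$. By the definition of the connecting map, the finitely supported cocycle $d\omega_0$ represents $[z]$. So $z=d(\omega_0+\omega_1)$ with $\omega_1$ finitely supported.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.hyp}]
By (H3) it suffices to construct a natural isomorphism $c\colon\cH(\Gamma)\to H^3_c(P;\Z)$. We shall use the following observation. Up to translation, $P$ has finitely many closed edge paths of any given length, and each of them bounds an integral $2$-chain. So if $\tau$ is a real $1$-cochain and $d\tau$ tends to zero at infinity, then so do the sums of $\tau$ along closed paths of bounded length. The same holds modulo $\Z$.

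Let $\theta$ be an asymptotic cocycle. Changing it within its $\approx$-class, we may assume that $\theta(y,x)=\overline{\theta(x,y)}$. Choose a real $1$-cochain $\tau$ with $e^{2\pi i\tau}=\theta$ on the edges of $P$. By the cocycle identity,
\[
d\tau=k+\omega,
\]
where $k$ is integer-valued and $\omega$ tends to zero at infinity. The cocycle $dk=-d\omega$ is integer-valued and tends to zero, so it is finitely supported. Put $c[\theta]=[dk]$.

Given $\tau$, the cochain $k$ is unique up to a finitely supported one. If we add to $\tau$ an integer cochain, a coboundary, or a cochain which tends to zero, then $k$ changes by a coboundary plus a finitely supported cochain. So $c$ is a well defined homomorphism.

To prove injectivity, suppose that $dk=dk_0$ with $k_0$ integer-valued and finitely supported. Since $P$ is contractible, $k-k_0=dj$ for an integer $1$-cochain $j$. Then $d(\tau-j)=k_0+\omega$ tends to zero. By the observation above, Lemma~\ref{L.dehn} applies to $\tau-j$. It gives $\varphi$ such that $\theta-e^{2\pi i\,d\varphi}$ tends to zero on the edges of the Cayley graph. By the cocycle identity, $\theta\approx e^{2\pi i\,d\varphi}$. So $\theta$ is trivial.

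To prove surjectivity, let $z$ be a finitely supported integer $3$-cocycle. Since $P$ is contractible, $z=dk$ with $k$ integer-valued. By Lemma~\ref{L.primitive}, $z=-d\omega$ with $\omega$ tending to zero. Then $k+\omega$ is a real cocycle, so $k+\omega=d\tau$ for some $\tau$. For $x,y\in\Gamma$ choose a shortest edge path $\gamma_{xy}$ in $P$ from $x$ to $y$, and put $\theta(x,y)=e^{2\pi i\tau(\gamma_{xy})}$. By the observation, $\theta$ is an asymptotic cocycle. By construction, $c[\theta]=[z]$.

Finally, a quasi-isometry induces a proper simplicial map from $P$ to a Rips complex with a larger parameter, and this map extends continuously to the boundary. Both $c$ and the connecting map commute with pullback along such maps, which include the inclusions between Rips complexes. This gives equivariance.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
Clearly (1) implies (2). Assume (2). Then $\Gamma$ is hyperbolic by Proposition~\ref{P.nonhyp}, and so it has property~A. Theorem~\ref{T.obstruction} gives $\cH(\Gamma)=0$, and (3) follows from Theorem~\ref{T.hyp}. If (3) holds, then $\cH(\Gamma)=0$ by Theorem~\ref{T.hyp}, and (1) follows from Theorem~\ref{T.obstruction}.
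\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.main}]
If $\Gamma$ is not hyperbolic, the automorphisms $\alpha_t$ of Proposition~\ref{P.nonhyp} lie in continuum many cosets of the liftable subgroup.

Suppose that $\Gamma$ is hyperbolic. By Theorem~\ref{T.blackbox}, \eqref{E.form} and Lemma~\ref{L.spatial}, every automorphism is the composition of some $\alpha_\theta$ with a liftable automorphism. By \eqref{E.oalpha}, $\alpha_\theta\alpha_{\theta'}^{-1}$ is liftable if and only if $[\theta]=[\theta']$. So the index is the cardinality of $\cH(\Gamma)\cong\check H^2(\partial\Gamma;\Z)\cong H^3_c(P;\Z)$, and this group is countable.
\end{proof}

\section{Automorphism groups}\label{S.out}

Let $f$ be a bijective coarse equivalence between cofinite subsets of $X$ and $Y$. The partial isometry $V_f\colon\delta_x\mapsto\delta_{f(x)}$ is essentially unitary, and it implements an isomorphism $f_*\colon\roeq(X)\to\roeq(Y)$.

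We use the following consequence of White and Willett's uniqueness theorem for Cartan subalgebras (\cite[Theorem E]{WW}, see also \cite{BV}). If $X$ has property~A, then every isomorphism $\cstu(X)\to\cstu(Y)$ has the form $\Ad(uV_f)$, where $u\in\cstu(Y)$ is a unitary and $f\colon X\to Y$ is a bijective coarse equivalence.

\begin{proposition}\label{P.form}
Suppose that $X$ has property~A and that the isomorphism $\Lambda\colon\roeq(X)\to\roeq(Y)$ is liftable on the diagonal. Then
\[
\Lambda=\Ad(u)\circ f_*\circ\alpha_\theta,
\]
where $u\in\roeq(Y)$ is a unitary, $f$ is a bijective coarse equivalence between cofinite subsets of $X$ and $Y$, and $[\theta]=o(\Lambda)$.
\end{proposition}

\begin{proof}
Take $\theta$ and $W$ as in \eqref{E.form}. By Proposition~\ref{P.tame} the automorphism $\alpha_\theta$ exists, and $\Lambda\circ\alpha_\theta^{-1}$ is implemented by $W$. By Lemma~\ref{L.spatial} it lifts to an isomorphism $\cstu(X')\to\cstu(Y')$. Apply the result of White and Willett to this lift.
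\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.out}]
If $\theta$ is trivial, then $\alpha_\theta$ is inner. If $f$ is close to the identity, then $V_f\in\cstu(X)$ and $f_*$ is inner. So we have homomorphisms from $\cH(X)$ and from $\NC(X)$ into $\Out(\roeq(X))$. The first is injective by \eqref{E.oalpha}, since inner automorphisms are liftable by Lemma~\ref{L.spatial}. Its image is normalized by the image of the second, because
\[
f_*\alpha_\theta f_*^{-1}=\alpha_{\theta'},\qquad\text{where }\theta'(x,y)\approx\theta(f^{-1}(x),f^{-1}(y)).
\]
We obtain a homomorphism $\cH(X)\rtimes\NC(X)\to\Out(\roeq(X))$. It is surjective by Theorem~\ref{T.blackbox} and Proposition~\ref{P.form}.

Suppose that $f_*\alpha_\theta=\Ad\pi(w)$, where $w\in\cstu(X)$ is essentially unitary. Then $\alpha_\theta$ is implemented by $V_f^*w$, so $\theta$ is trivial. Also, $V_f^*w$ commutes with the diagonal modulo compact operators. By Theorem~\ref{T.JP}, $V_f\equiv w\lambda$ for some $\lambda\colon X\to\T$, and so $V_f\in\cstu(X)$. Approximating $V_f$ within $\frac12$ by an operator of finite propagation shows that $f$ is close to the identity. This proves injectivity.

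A nonelementary hyperbolic group $\Gamma$ is nonamenable. By Whyte's theorem (\cite{Wh}), each of its quasi-isometries is close to a bijection. So $\NC(\Gamma)=\QI(\Gamma)$, and the second formula follows from Theorem~\ref{T.hyp}.
\end{proof}

For example, let $\Gamma$ be the fundamental group of a closed hyperbolic $3$-manifold. Under $\OCA$ and $\MA$ we get $\Out(\roeq(\Gamma))\cong\Z\rtimes\QI(\Gamma)$, where a quasi-isometry acts on $\Z$ by its degree on the boundary sphere.

The proof of the last theorem uses the Dirac monopole on $\Z^3$.

\begin{proof}[Proof of Theorem~\ref{T.index}]
Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. For $x\in\Z^3\setminus\{0\}$ let $e(x)$ be the rank one projection onto the positive eigenspace of $\sum_jx_j\sigma_j$, and let $e(0)$ be any rank one projection. Choose a unit vector $s(x)\in\C^2$ in the range of $e(x)$, and put $\kappa(x,y)=\langle s(y),s(x)\rangle$.

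For $x\neq0$ the projection $e(x)$ is a continuous function of the direction of $x$. So $\|e(x)-e(y)\|\approx0$. It follows that $|\kappa|\approx1$ and
\[
\kappa(x,y)\kappa(y,z)=\langle e(y)s(z),s(x)\rangle\approx\kappa(x,z).
\]
Hence there is a tame asymptotic cocycle $\theta\approx\kappa$. Let $\alpha=\alpha_\theta$. With $V\delta_x=\delta_x\otimes s(x)$, we have
\[
\alpha(\pi(a))=\pi(V^*(a\otimes1)V)\qquad(a\in\cstu(\Z^3)).
\]

The Fourier transform identifies $\ell_2(\Z^3)\otimes\C^2$ with the square integrable spinors on the flat torus $\T^3$, and it identifies $C(\T^3)$ with a subalgebra of $\cstu(\Z^3)$. Up to finite rank, $VV^*$ is the positive spectral projection of the Dirac operator. Let $u\colon\T^3\to\mathrm{SU}(2)$ be smooth and of degree one. It is a unitary in $M_2(\cstu(\Z^3))$. The image of $\pi(u)$ under $\alpha$ has the same index as the Toeplitz operator obtained by compressing $u$ to the positive spectral subspace. By the index theorem for Toeplitz operators (\cite{BD}), this index is $\pm1$.

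By Lemma~\ref{L.spatial}, liftable automorphisms preserve the Fredholm index. So do all automorphisms homotopic to them.
\end{proof}

\section{Concluding remarks}\label{S.remarks}

Theorems~\ref{T.main} and~\ref{T.obstruction} apply without any approximation property, but our computation of the full outer automorphism group does not. Property~A was used there both to realize every cocycle and to apply the theorem of White and Willett.

\begin{question}
Let $X$ be a u.l.f.\ space without property~A. Which classes in $\cH(X)$ are of the form $o(\Lambda)$? Is each of them represented by a tame cocycle?
\end{question}

Finite presentability was used in Step 3 of the proof of Proposition~\ref{P.nonhyp}. By Theorem~\ref{T.obstruction}, for a finitely generated group with property~A the lifting problem has a positive answer exactly when $\cH(\Gamma)=0$.

\begin{question}
Is there a geometric description of the infinitely presented groups $\Gamma$ with $\cH(\Gamma)=0$?
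\end{question}

Finally, we have not considered the coronas of nonuniform Roe algebras, which are the subject of \cite[Problem 9.1]{BFV}. It would be interesting to know whether $\cH(X)$ also governs the lifting of their automorphisms.

\end{document}
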